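# Online Preemptive Weighted Matching: Ratio 3.758, Lower Bound 2.678, and the Exact Fractional Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximum weight matching when edges arrive online and accepted edges may later be discarded. The best competitive ratio of a randomized algorithm was known to lie between 2 and θ ≈ 5.357, where θ = 2(1 + ln θ). We improve both bounds. We give a 3.758-competitive algorithm for general graphs, and we prove a lower bound of θ/2 ≈ 2.678 that holds even for bipartite graphs. We also show that θ/2 is exactly the optimal ratio for fractional matchings.

## 1. Introduction

The edges of a finite simple graph arrive one at a time with nonnegative weights $w_e$. An algorithm maintains a matching $M$. It may add an edge only when that edge arrives, and it may discard an edge at any time. The input is fixed in advance. The algorithm is *$C$-competitive* if $\mathrm{OPT}\le C\,\mathbb E\,w(M)$ on every input, where OPT is the maximum weight of a matching.

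A *fractional* algorithm maintains values $x_e\ge0$ with $\sum_{e\ni u}x_e\le1$ for every vertex $u$. It sets $x_e$ when $e$ arrives and may only decrease it afterwards. Its profit is $\sum_e w_ex_e$. The marginals $x_e=\Pr[e\in M]$ of a randomized algorithm form a deterministic fractional algorithm with the same expected profit. Hence lower bounds for fractional algorithms apply to randomized ones.

Throughout, $\theta=5.3566\ldots$ denotes the root greater than 2 of $\theta=2(1+\ln\theta)$.

### Previous results

The optimal deterministic ratio is $3+2\sqrt2\approx5.828$. The algorithm is due to McGregor [10] and the lower bound to Badanidiyuru Varadaraja [3]. Epstein, Levin, Segev and Weimann [5] gave a randomized $\theta$-competitive algorithm in 2012. To our knowledge this has remained the best upper bound; see, for example, the 2026 account in [11].

The same paper [5] proved a randomized lower bound of $1+\ln2\approx1.693$. Huang et al. [8] raised it to $1.707$, and Kiss and Sharifi [9] to $1.766$. Assadi, Jiang and Xiang [2] then proved a lower bound of 2. All these lower bounds use unweighted graphs, where the greedy algorithm has ratio 2. The unweighted problem is therefore settled, and any larger lower bound must use weights.

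### New results

**Theorem 1.** There is a randomized preemptive algorithm for maximum weight matching in general graphs with competitive ratio less than $3.758$.

**Theorem 2.** No randomized or fractional preemptive algorithm has competitive ratio less than $\theta/2=2.678\ldots$, even on bipartite graphs.

**Theorem 3.** There is a deterministic fractional preemptive algorithm for general graphs with competitive ratio $\theta/2$. By Theorem 2, this is optimal.

| | Previously known | This paper |
|---|---|---|
| Randomized, upper bound | 5.357 [5] | **3.758** |
| Randomized, lower bound | 2 [2] | **2.678** |
| Fractional | at most 5.357 [5] | **exactly θ/2** |

In particular, the weighted problem is strictly harder than the unweighted one for randomized algorithms. We do not determine the exact randomized ratio.

The proof of Theorem 1 uses the absence of parallel edges. A separate argument beats $\theta$ without that assumption.

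**Theorem 4.** If parallel edges are allowed, there is a $4.72$-competitive preemptive algorithm that uses 12 random bits in total.

### Ideas taken from earlier work

Exponential dual variables for free disposal come from Feldman et al. [7]. Analysing them one weight level at a time follows Devanur et al. [4]. Fahrbach et al. [6] combined this analysis with negatively correlated choices. Those papers treat one-sided vertex arrivals.

Our lower bound borrows three ideas from [2]: hidden coordinates, reflected gambler's-ruin walks, and matching each vertex when its walk attains its maximum. The weights and the potential function that take the bound beyond 2 are new.

The constant $\theta/2$ is also the optimal randomized ratio for the buyback problem with penalty factor 1, as shown by Ashwinkumar and Kleinberg [1]. Our proofs do not rely on any of these results.

## 2. Preliminaries

If $y\ge0$ and $y_u+y_v\ge w_{uv}$ for every edge $uv$, then
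$$\mathrm{OPT}\le\sum_u y_u. \tag{1}$$

Write $f\succ e$ if $w_f>w_e$, or if $w_f=w_e$ and $f$ arrived earlier.

Our randomized algorithms *select* some edges on arrival. The selected edges need not form a matching. At any time, let $M$ consist of the selected edges that are $\succ$-largest among the selected edges at both of their endpoints. This is a matching. An arrived edge that is outside $M$ never enters it later, so this is a legal preemptive algorithm.

**Lemma 5.** Let $m_u$ be the largest weight of a selected edge at $u$, or 0 if there is none. Then
$$w(M)\ \ge\ \sum_u m_u-\sum_{e\text{ selected}}w_e .$$

*Proof.* A selected edge that is $\succ$-largest at exactly $i$ of its endpoints contributes $(i-1)w_e$ to the right side. It contributes $w_e$ to the left side if $i=2$, and 0 otherwise. ∎

Given parameters $C,\lambda>0$, define for $s\ge0$
$$a=Ce^{-\lambda},\qquad g(s)=\min(s,1),\qquad \psi(s)=ae^{\lambda g(s)},\qquad \Phi(s)=\frac{\psi(s)-a}{\lambda}. \tag{2}$$
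The function $\Phi$ is continuous and nondecreasing, with $\Phi(0)=0$ and $\Phi(1)=(C-a)/\lambda$. We have $Cg'-\Phi'=C-\psi$ both on $(0,1)$ and on $(1,\infty)$. Therefore, for $s,p\ge0$,
$$C\big[g(s+p)-g(s)\big]-\big[\Phi(s+p)-\Phi(s)\big]=Cp-\int_s^{s+p}\psi. \tag{3}$$

For a vertex $u$ and a *level* $t\ge0$, let $E_u(t)$ be the set of edges at $u$ that have arrived and have weight greater than $t$. When we consider one arrival, a superscript $+$ denotes a value after the arrival, and $\Delta$ denotes its increase.

## 3. The optimal fractional algorithm

We prove Theorem 3 first, since it is the model for Theorem 1. In (2), take $C=\theta/2$ and $\lambda=\ln\theta=C-1$. Then $a=1/2$ and $\Phi(1)>1$.

**Algorithm.** Each edge receives a permanent number $p_e\in[0,1]$ on arrival. Put
$$X_u(t)=\sum_{e\in E_u(t)}p_e,\qquad y_u=\int_0^\infty\Phi(X_u(t))\,dt .$$
When $e=uv$ arrives, let $p_e\ge0$ be the smallest value for which $y_u^++y_v^+\ge w_e$. The value 1 suffices, since $\Phi(1)>1$. By continuity, $p_e>0$ implies $y_u^++y_v^+=w_e$.

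Each vertex retains its heaviest unit of mass. That is, we set
$$k_u(e)=\min\Big\{p_e,\ \max\Big(0,\,1-\sum_{f\ni u,\ f\succ e}p_f\Big)\Big\},\qquad x_{uv}=\min\{k_u(uv),k_v(uv)\}.$$
Then $x$ is a fractional matching, and each $x_e$ only decreases after $e$ arrives.

**Analysis.** For $e=uv$ we have $x_e\ge k_u(e)+k_v(e)-p_e$. Also $\sum_{e\in E_u(t)}k_u(e)=g(X_u(t))$. Hence the profit is at least
$$P=\sum_u\int_0^\infty g(X_u(t))\,dt-\sum_e p_ew_e .$$

Consider the arrival of $e=uv$, with weight $w$ and $p=p_e$. Only the levels $t<w$ at $u$ and $v$ change. Fix one such level and endpoint, and abbreviate its load by $X$. By (3) and the monotonicity of $\psi$,
$$C\Big(\Delta g(X)-\frac p2\Big)-\Delta\Phi(X)=\frac{Cp}2-\int_X^{X+p}\psi\ \ge\ p\Big(\frac C2-\frac12-\lambda\Phi(X^+)\Big)=\lambda p\Big(\frac12-\Phi(X^+)\Big).$$
Integrating over $t\in[0,w)$ and adding the two endpoints gives
$$C\,\Delta P-\Delta(y_u+y_v)\ \ge\ \lambda p\,(w-y_u^+-y_v^+)=0 .$$
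Thus $\sum_u y_u\le CP$ at all times. The $y_u$ never decrease, so they cover every arrived edge. By (1), $\mathrm{OPT}\le CP$. This proves Theorem 3. ∎

## 4. The randomized algorithm

By Lemma 5, we want the selections at each vertex to overlap as little as possible. We split the vertices at random into *proposers* and *receivers*, and use only edges that join the two classes. A proposer makes its selections as disjoint as possible. A receiver sees independent selections. The random split adds variance to the loads, and Lemma 8 shows that this costs nothing in the ratio.

### 4.1 Constants

Take
$$\lambda=1.9,\qquad C=\frac{\lambda}{1-e^{-\lambda}-\frac1{1+\lambda}}=3.7578\ldots,\qquad c=\frac{C}{1+\lambda}=1.2958\ldots,$$
and define $a,\psi,\Phi$ by (2). Then $a=0.5620\ldots$ and $\Phi(1)=1.6820\ldots$. The definition of $C$ says that $a+c+\lambda=C$, so
$$C-c=\lambda c,\qquad \lambda c-a=\lambda. \tag{4}$$
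We also use three numerical inequalities:
$$c\ge1,\qquad \Phi(1)+c\ge2,\qquad c-1+\tfrac12\Phi(1)\ \ge\ \tfrac14 C. \tag{5}$$
In the last one, the left side exceeds $1.13$ and the right side is below $0.94$.

### 4.2 The deterministic part

Each edge again receives a permanent number $p_e\in[0,1]$. These numbers depend only on the input.

Let $(\xi_e)$ be independent uniform $\{0,1\}$ variables, used only to define the expectations below. Put
$$S_u(t)=\sum_{e\in E_u(t)}p_e\xi_e,\qquad z_u(t)=1-\prod_{e\in E_u(t)}\Big(1-\frac{p_e}2\Big),$$
$$G_u(t)=\frac{\mathbb E\,g(S_u(t))+z_u(t)}2,\qquad Y_u(t)=\frac{\mathbb E\,\Phi(S_u(t))+c\,z_u(t)}2,\qquad y_u=\int_0^\infty Y_u(t)\,dt .$$

When $e=uv$ arrives, let $p_e\ge0$ be the smallest value for which $y_u^++y_v^+\ge w_e$.

The value 1 suffices. By (5), it makes $Y^+(t)\ge(\Phi(1)+c)/4\ge1/2$ at both endpoints for all $t<w_e$. By continuity,
$$p_e\,(w_e-y_u^+-y_v^+)=0. \tag{6}$$
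The $y_u$ never decrease, so (1) applies to them.

### 4.3 The random part

When a vertex $u$ first appears, it becomes a proposer or a receiver with probability $1/2$ each. It also draws $\tau_u$ uniformly from $[0,1)$. All these choices are independent. Each proposer keeps a step function $h_u:[0,1)\to[0,\infty)$, initially zero.

An edge is *active* if it joins a proposer to a receiver. Inactive edges are never selected. When an active edge $e$ with proposer $u$ arrives, do the following.

1. Let $I_e\subseteq[0,1)$ be a set of measure $p_e$ on which $h_u$ is smallest, breaking ties from left to right.
2. Select $e$ if and only if $\tau_u\in I_e$.
3. Replace $h_u$ by $\max(h_u,w_e)$ on $I_e$, whether or not $e$ was selected.

The matching $M$ is obtained from the selected edges as in Section 2.

**Lemma 6.** Every edge $e$ is selected with probability $p_e/2$. For every $u$ and $t\ge0$, we have $\Pr[m_u>t]=G_u(t)$.

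*Proof.* Condition on the roles of all vertices. The functions $h_u$ and the sets $I_e$ are then deterministic, and an active edge $e$ is selected with probability $p_e$. Each edge is active with probability $1/2$, which proves the first claim.

Suppose that $u$ is a proposer. Then $m_u=h_u(\tau_u)$. Let $\mu$ be the measure of $\{h_u>t\}$. An active edge $e$ at $u$ with $w_e\le t$ leaves $\mu$ unchanged. One with $w_e>t$ changes it to $\min(1,\mu+p_e)$, because $I_e$ uses the points of $\{h_u\le t\}$ first. Hence
$$\Pr[m_u>t\mid\text{roles}]=g\Big(\sum_{e\in E_u(t)}p_e\mathbf 1[e\text{ active}]\Big).$$

Suppose instead that $u$ is a receiver. Its active edges have distinct proposers, so they are selected independently. Hence
$$\Pr[m_u>t\mid\text{roles}]=1-\prod_{e\in E_u(t)}\big(1-p_e\mathbf 1[e\text{ active}]\big).$$

Given only the role of $u$, the indicators $\mathbf 1[e\text{ active}]$ for $e\ni u$ are independent fair bits, again because the other endpoints are distinct. So the two displays have conditional expectations $\mathbb E\,g(S_u(t))$ and $z_u(t)$. Their average is $G_u(t)$. ∎

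Lemmas 5 and 6 give
$$\mathbb E\,w(M)\ \ge\ P:=\sum_u\int_0^\infty G_u(t)\,dt-\frac12\sum_e p_ew_e. \tag{7}$$

### 4.4 Analysis

**Lemma 7.** Let $s,p\ge0$ and $A=\frac12\big(\Phi(s)+\Phi(s+p)\big)$. Then
$$\int_s^{s+p}\psi\ \le\ p(a+\lambda A)+\frac{\lambda p^2}{2}(c-1+A).$$

*Proof.* Since $\psi=a+\lambda\Phi$, the first term on the right is the trapezoid estimate of the integral. The second term is nonnegative. If $1\notin(s,s+p)$, then $\psi$ is convex on $[s,s+p]$, and the claim follows.

Otherwise let $d=s+p-1\in(0,p)$. The function $r\mapsto\psi(r)+\lambda C\max(r-1,0)$ is convex, since its derivative is $\lambda\psi(r)$. The trapezoid bound for this function gives
$$\int_s^{s+p}\psi\ \le\ p(a+\lambda A)+\lambda C\Big(\frac{pd}2-\frac{d^2}2\Big)\ \le\ p(a+\lambda A)+\frac{\lambda p^2}2\cdot\frac C4 .$$
In this case $A\ge\Phi(1)/2$, so $C/4\le c-1+A$ by (5). ∎

**Lemma 8.** Suppose that an edge $uv$ of weight $w$ is given any value $p\in[0,1]$. Then
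$$C\,\Delta P-\Delta(y_u+y_v)\ \ge\ \frac{\lambda p}{2}\Big(1+\frac p2\Big)\,(w-y_u^+-y_v^+).$$

*Proof.* Fix one endpoint and a level $t<w$, and omit both from the notation. Let $S$ and $z$ be the quantities before the arrival. Put
$$F^+=\mathbb E\,\Phi(S^+)=\tfrac12\,\mathbb E\big[\Phi(S)+\Phi(S+p)\big].$$
Then $z^+=z+\frac p2(1-z)$ and $2Y^+=F^++cz^+$. Moreover,
$$4\Delta G=\mathbb E[g(S+p)-g(S)]+p(1-z),\qquad 4\Delta Y=\mathbb E[\Phi(S+p)-\Phi(S)]+cp(1-z).$$

Let $Q=C(\Delta G-p/4)-\Delta Y$. By (3) and (4),
$$4Q=\lambda cp(1-z)-\mathbb E\int_S^{S+p}\psi .$$
Since $1-z^+=(1-p/2)(1-z)$, we have $1-z\ge(1+p/2)(1-z^+)$. Combining this with Lemma 7, and then using (4), we get
$$
\begin{aligned}
4Q&\ge \lambda p\Big(1+\frac p2\Big)(c-cz^+)-p(a+\lambda F^+)-\frac{\lambda p^2}2(c-1+F^+)\\
&=p(\lambda c-a)+\frac{\lambda p^2}2-\lambda p\Big(1+\frac p2\Big)(F^++cz^+)\\
&=\lambda p\Big(1+\frac p2\Big)(1-2Y^+).
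\end{aligned}
$$

Levels $t\ge w$ do not change. Therefore $C\Delta P-\Delta(y_u+y_v)$ is the sum over the two endpoints of $\int_0^wQ\,dt$. Finally, $\int_0^wY_u^+(t)\,dt\le y_u^+$, and likewise for $v$. ∎

*Proof of Theorem 1.* By (6) and Lemma 8, the quantity $CP-\sum_uy_u$ never decreases. It starts at 0. Hence, by (1) and (7),
$$\mathrm{OPT}\le\sum_uy_u\le CP\le C\,\mathbb E\,w(M),\qquad C<3.758 .\qquad∎$$

**Remark (efficiency).** Fix $N=10^4$, and at each arrival round $p_e$ down to a multiple of $1/N$. The right side of Lemma 8 remains nonnegative. Each $Y^+(t)$ is $\frac{C+c}{4}$-Lipschitz in $p$, so every edge is covered to at least $(1-3/N)w_e$. The ratio is then at most $C/(1-3/N)<3.76$. The law of $g(S_u(t))$ now has at most $N+1$ atoms, and it changes with $t$ only at edge weights. This version therefore uses polynomially many arithmetic operations.

## 5. The lower bound

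We prove Theorem 2. It suffices to consider a deterministic fractional algorithm on a random input.

In the construction, every vertex follows a random walk. Edges join vertices whose walks are currently at the same position, and the weight of an edge is that position. For almost all edges, the two walks then move in opposite directions. For a few hidden edges, the two walks stay together. The optimum uses only hidden edges.

### 5.1 The input

Fix an integer $n\ge2$. Let $(W_i)_{i\ge0}$ be a simple symmetric random walk started at 1 and absorbed at $0$ and $2n$. It is a bounded martingale and is absorbed almost surely. By optional stopping, it reaches $k\in\{1,\dots,2n\}$ with probability $1/k$. Since $\sum_{k\le n}1/k>\ln n$, we can fix $T$ so large that
$$\Pr[W_T>0]\le\frac1n,\qquad \mathbb E\Big[\min\big(n,\max_{i<T}W_i\big)\Big]\ge\ln n. \tag{8}$$

Let $D=nT$. The vertex set is the hypercube $V=\{0,1\}^{[T]\times[D]}$. Choose $J_1,\dots,J_T\in[D]$ and $\sigma_1,\dots,\sigma_T\in\{-1,1\}$ independently and uniformly. For $v\in V$, put
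$$\chi_i(v)=\prod_{r\le i}\ \prod_{j\ne J_r}(-1)^{v_{r,j}} .$$
Set $Z_0(v)=1$, and for $i\in[T]$ let
$$Z_i(v)=\begin{cases}Z_{i-1}(v)+\sigma_i\chi_i(v)&\text{if }0<Z_{i-1}(v)<2n,\\ Z_{i-1}(v)&\text{otherwise.}\end{cases}$$

Given all the $J_r$ and $\sigma_1,\dots,\sigma_{i-1}$, the sign $\sigma_i\chi_i(v)$ is uniform. So each walk $Z(v)$ has the law of $W$. Also, $Z_{i-1}(v)$ depends only on $(J_r,\sigma_r)_{r<i}$ and on the coordinates $v_{r,j}$ with $r<i$.

The edges arrive in rounds $i=1,\dots,T$. In round $i$, go in a fixed order through all pairs $u,v$ that differ in exactly one coordinate, where that coordinate has the form $(i,j)$. For such a pair, $Z_{i-1}(u)=Z_{i-1}(v)=:k$. If $1\le k\le n$, present the edge $uv$ with weight $k$. Call the edge *special* if $j=J_i$, and *ordinary* otherwise.

The graph is a subgraph of the hypercube, so it is simple and bipartite. We use three properties.

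**(A)** The input up to the end of round $i$ depends only on $(J_r,\sigma_r)_{r<i}$.

**(B)** Flipping a coordinate $(i,J_i)$ changes no $\chi_r$. So the endpoints of a special edge have identical walks.

**(C)** Let $uv$ be an ordinary edge of round $i$ with weight $k$. For every $r\ge i-1$, either $Z_r(u)+Z_r(v)=2k$, or one of $Z_r(u),Z_r(v)$ is 0.

To verify (C), note that it holds for $r=i-1$, and that $\chi_r(u)=-\chi_r(v)$ for all $r\ge i$. If the two positions are positive and sum to $2k\le2n$, then neither walk is absorbed, and the next two steps cancel. If one position is 0, it stays 0.

### 5.2 The optimum

Let $k(v)=\min(n,\max_{i<T}Z_i(v))$. Let $i(v)$ be the first $i\in[T]$ with $Z_{i-1}(v)=k(v)$. Match $v$ along its special edge of round $i(v)$, which is present and has weight $k(v)$. By (B), the other endpoint chooses the same edge. This gives a perfect matching of weight $\frac12\sum_vk(v)$. By (8),
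$$\mathbb E\,\mathrm{OPT}\ \ge\ \tfrac12|V|\ln n. \tag{9}$$

### 5.3 The algorithm's profit

Let $x_e(i)$ be the value of $e$ at the end of round $i$.

**Special edges.** At the end of round $i$, the edges of that round carry profit at most $n|V|/2$. By (A), their weights and values at that time are independent of $J_i$. So the special ones carry expected profit at most $n|V|/(2D)$. Values only decrease later. Summing over the $T$ rounds, the expected final profit from special edges is at most $|V|/2$.

**Ordinary edges.** Let $\eta(z)=z\ln z$, with $\eta(0)=0$. For $k>0$, define $f_k(0)=0$ and
$$f_k(z)=\begin{cases}\dfrac z\theta\Big(1+\ln\dfrac{\theta k}{z}\Big)&\text{if }0<z\le\theta k,\\[1ex] k&\text{if }z\ge\theta k.\end{cases}$$
This function is continuous on $[0,\infty)$. For $z>0$,
$$f_k'(z)=\frac1\theta\max\Big(0,\ln\frac{\theta k}z\Big),\qquad \Big(f_k+\frac\eta\theta\Big)'(z)=\frac{1+\ln\max(z,\theta k)}{\theta}.$$
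Consequently:

- $f_k$ is concave, and $0\le f_k\le k$;
- $f_k+\eta/\theta$ is convex;
- $f_k(k)=k(1+\ln\theta)/\theta=k/2$, by the definition of $\theta$.

For an ordinary edge $e=uv$ of round $i$ and weight $k$, and for $r\ge i-1$, put
$$U_e(r)=k-f_k(Z_r(u))-f_k(Z_r(v)).$$
Then $U_e(i-1)=0$. We also have $U_e(r)\ge0$, by (C). Indeed, if the two positions sum to $2k$, this follows from concavity and $f_k(k)=k/2$. If one position is 0, it follows from $f_k\le k$.

Let $O_i$ be the set of ordinary edges of rounds $1,\dots,i$. Define $\Psi_0=0$ and
$$\Psi_i=\sum_{e\in O_i}x_e(i)\,U_e(i).$$
Edges of round $i$ have $U_e(i-1)=0$. Older edges have $U_e(i-1)\ge0$ and $x_e(i)\le x_e(i-1)$. Therefore
$$\sum_{e\in O_i}x_e(i)\,U_e(i-1)\ \le\ \Psi_{i-1}. \tag{10}$$

Let $\mathbb E_i$ denote expectation conditional on all the $J_r$ and on $\sigma_1,\dots,\sigma_{i-1}$. By (A), this conditioning fixes $O_i$, the weights of its edges, and $x(i)$. Also $\mathbb E_iZ_i(v)=Z_{i-1}(v)$. Put
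$$d_i(v)=\mathbb E_i\,\eta(Z_i(v))-\eta(Z_{i-1}(v)).$$
Jensen's inequality for $\eta$ gives $d_i(v)\ge0$. Jensen's inequality for $f_k+\eta/\theta$ gives, for every $k$,
$$f_k(Z_{i-1}(v))-\mathbb E_if_k(Z_i(v))\ \le\ d_i(v)/\theta .$$
Hence $\mathbb E_iU_e(i)\le U_e(i-1)+(d_i(u)+d_i(v))/\theta$ for each $e=uv\in O_i$.

Multiply by $x_e(i)$ and sum over $e\in O_i$. Using (10) and the vertex constraints, we obtain
$$\mathbb E_i\Psi_i\ \le\ \Psi_{i-1}+\frac1\theta\sum_{v\in V}d_i(v).$$
Now take expectations and sum over $i$. The terms $\mathbb E\,d_i(v)$ telescope. We have $\eta(1)=0$, $\eta(z)\le z\ln(2n)$ on $[0,2n]$, and $\mathbb EW_T=1$. Thus
$$\mathbb E\,\Psi_T\ \le\ \frac{|V|}\theta\,\mathbb E\,\eta(W_T)\ \le\ \frac{|V|\ln(2n)}\theta .$$

For $k\le n$ we have $f_k(z)\le n\,\mathbf 1[z>0]$. The vertex constraints therefore give
$$\sum_{e\in O_T}w_ex_e(T)\ \le\ \Psi_T+n\,\big|\{v:Z_T(v)>0\}\big| .$$
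By (8), the last term has expectation at most $|V|$.

**Conclusion.** Adding the two kinds of edges, the expected profit is at most $|V|\big(\ln(2n)/\theta+3/2\big)$. By (9), the competitive ratio is at least
$$\frac{\frac12\ln n}{\ln(2n)/\theta+3/2}.$$
This tends to $\theta/2$ as $n\to\infty$, which proves Theorem 2. ∎

## 6. Parallel edges

We prove Theorem 4. This section uses its own constants.

Let $C=4.715\ldots$ be the root greater than 2 of $C=3+2\ln(C/2)$. Put $\lambda=C-2$ and $b=(\lambda-1)/(2\lambda)$. Then $e^{\lambda b}=C/2$, and the interval $[b,1-b]$ has length $1/\lambda$. Let $R$ be uniform on this interval, with distribution function $H$. Define
$$\varphi(q)=\min(e^{\lambda q},C/2),\qquad \Gamma(q)=\int_0^q\varphi .$$
For $q\in[0,1]$,
$$C\,H(q)+\varphi(q)(1-H(q))\ \le\ 1+\lambda\Gamma(q). \tag{11}$$
Indeed, both sides equal $e^{\lambda q}$ on $[0,b]$, and both equal $\frac C2(1+H(q))$ on $[b,1-b]$. On $[1-b,1]$, the left side is constant and the right side increases.

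**Algorithm.** We maintain $K=2^{12}$ deterministic copies, each with its own set of selected edges. The algorithm follows one copy, chosen uniformly at the start. Let $m_u^j$ be the value of $m_u$ in copy $j$. Let $q_u(t)$ be the fraction of copies with $m_u^j>t$, and put $y_u=\int_0^\infty\Gamma(q_u(t))\,dt$.

For an arriving edge $e=uv$ of weight $w$, define in terms of the current state
$$\kappa_u(j)=\int_0^w\Big(C\,\mathbf 1[m_u^j>t]+\varphi(q_u(t))\,\mathbf 1[m_u^j\le t]\Big)\,dt ,$$
and define $\kappa_v(j)$ likewise. While $y_u+y_v<w$, select $e$ in a copy $j$ with $\kappa_u(j)+\kappa_v(j)<Cw$, and update the state.

**Such a copy exists.** Rank the copies by decreasing $m_u^j$. Since $\varphi\le C$, the cost $\kappa_u$ is nonincreasing in the rank. The copy of rank $\lceil KR\rceil$ has $m_u^j>t$ exactly when $R\le q_u(t)$. By (11), its expected cost is at most $w+\lambda y_u$.

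Since $1-R$ has the same law as $R$, the copy of rank $\lceil K(1-R)\rceil$ at $v$ has expected cost at most $w+\lambda y_v$. Almost surely these two ranks sum to $K+1$. So for some $i$, the cost of rank $i$ at $u$ and the cost of rank $K+1-i$ at $v$ sum to at most $2w+\lambda(y_u+y_v)<Cw$.

There are $K+1-i$ copies of rank at least $i$ at $u$, and $i$ copies of rank at least $K+1-i$ at $v$. Some copy lies in both sets, and it has the required property.

Any copy with this property has $m_u^j,m_v^j<w$. So no copy is used twice for $e$, and the loop terminates.

**Analysis.** Define $\tilde y_u$ like $y_u$, with $\Gamma(i/K)$ replaced by $\frac1K\sum_{l=0}^{i-1}\varphi(l/K)$. Then $y_u\le e^{\lambda/K}\tilde y_u$. Selecting $e$ in copy $j$ increases $\tilde y_u+\tilde y_v$ by
$$\frac{\kappa_u(j)+\kappa_v(j)-Cm_u^j-Cm_v^j}{K}\ <\ \frac CK\,(w-m_u^j-m_v^j).$$
It increases the right side of Lemma 5 for copy $j$ by exactly $w-m_u^j-m_v^j$. Hence $\sum_u\tilde y_u\le C\,\mathbb E\,w(M)$. The $y_u$ cover every edge, so (1) gives $\mathrm{OPT}\le Ce^{\lambda/K}\,\mathbb E\,w(M)$. Since $Ce^{\lambda/K}<4.72$, Theorem 4 follows. ∎
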